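\documentclass[12pt,a4paper,fleqn]{article}
\usepackage{a4wide,amsmath,amssymb,amsfonts}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\e}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\qed}{\nopagebreak\hspace*{\fill}$\blacksquare$\par\medskip}

\begin{document}

\begin{center}
{\bf\Large Fractional Brownian motion with $H\leq 1/4$ rolled on a Riemannian manifold and applications}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
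\end{center}

\begin{abstract}
We prove a limit theorem for the development on a Riemannian manifold of the dyadic interpolations of a fractional Brownian motion with Hurst parameter $H\leq 1/4$. If the curvature is nondegenerate, then on the time scale $2^{-n(1-2H)(1-4H)}$ (or $n^{-1/2}$ if $H=1/4$) the developments converge in law to a Markov diffusion. Its diffusivity is proportional to the power $1-2H$ of the square of the curvature tensor. On spheres and hyperbolic spaces the limit is an ordinary Brownian motion. As applications, we find the limit of these Wong--Zakai approximations at fixed times on compact manifolds, and the exact rate of explosion of the approximations of $dz=\bar z\,dX$.
\end{abstract}

\section{Introduction}

Let $X=(X^1,\dots,X^d)$, $d\geq2$, be a fractional Brownian motion (fBm) with independent components and Hurst parameter $H\in(0,1/4]$, and let $M$ be a complete Riemannian manifold of dimension $d$. Our aim is to find the process obtained by rolling $X$ onto $M$. This is the basic geometric equation of Stratonovich calculus, and $H\leq1/4$ is the range where rough path theory gives no limit for its natural approximations.

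Let $X^n$ be the piecewise linear interpolation of $X$ at the times $j2^{-n}$. Let $\pi:O(M)\to M$ be the bundle of orthonormal frames $u:\R^d\to T_xM$, and $V_1,\dots,V_d$ its canonical horizontal vector fields (see \cite{Hsu}). Given a frame $u_0$ above $x_0$, the development $x^n$ of $X^n$ is defined by
\begin{equation}\label{dev}
du^n_t=\sum_{i=1}^dV_i(u^n_t)\,dX^{n,i}_t,\qquad u^n_0=u_0,\qquad x^n_t=\pi(u^n_t).
\end{equation}
It is the broken geodesic whose steps are the increments of $X$, read in a frame carried along by parallel transport. Set
\begin{align*}
&\theta_n=2^{-n(1-4H)},&&\sigma^2=\frac18\sum_{k\geq1}\big((k+1)^{2H}-(k-1)^{2H}\big)^2&&\text{if }H<1/4,\\
&\theta_n=(n\log2)^{-1},&&\sigma^2=\frac18&&\text{if }H=1/4.
\end{align*}
With $R$ the curvature tensor and $(e_i)$ an orthonormal basis of $T_xM$, define
\begin{equation}\label{gen}
\Lambda(x)=-\frac{\sigma^2}2\sum_{i<j}R(e_i,e_j)^2,\qquad
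\LL f=\frac{\Gamma(2H+1)}2\dv\big(\Lambda^{1-2H}\nabla f\big).
\end{equation}
The endomorphism $\Lambda(x)$ is symmetric and nonnegative. On the open set $M_+$ where it is invertible, $\LL$ is elliptic with smooth coefficients. Here is our main result.

\begin{theorem}\label{main}
Let $H\leq1/4$ and $x_0\in M_+$. Assume that the diffusion $\xi$ on $M_+$ with generator $\LL$ and starting point $x_0$ has infinite lifetime. Then, as $n\to\infty$,
\[
\big(x^n_{\theta_n^{1-2H}t}\big)_{t\geq0}\overset{\rm Law}{\longrightarrow}(\xi_t)_{t\geq0}\qquad\text{in }C([0,\infty),M).
\]
\end{theorem}

The assumptions hold, for instance, on every compact manifold with nondegenerate Ricci tensor. They also hold in constant curvature $K\neq0$. There $\Lambda=\frac12\sigma^2(d-1)K^2$, so $\xi$ is a Brownian motion on $M$ run at constant speed.

The mechanism is as follows. In time $\theta_n$ the small loops of $X^n$ enclose a signed area of order one. Through the curvature this area rotates the frame, while the point moves only by $\theta_n^H$. The rotation destroys the negative correlations of the increments of $X$. Thus $x^n$ behaves like a random walk, which needs $\theta_n^{-2H}$ such steps to cover a unit distance. The difficulty is that rotation and displacement come from the same non-Markovian noise. We separate them by conditioning on a part of the white noise in Takenaka's representation of fBm \cite{Ta}. The key estimate, Lemma \ref{cond}, describes the conditional expectation of the whole signature of $X^n$. It allows us to use the classical method of perturbed test functions (see \cite{EK}).

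\medskip
In dimension one, Nualart and Zeineddine \cite{NZ} showed that symmetric weighted odd-power variations of fBm create an independent Brownian motion for every $H<1/2$. The same Brownian motion gives the correction term in the change-of-variable formula in law of \cite{NRS}. In those results it does not act back on the process. Here it does, and symmetric sums appear twice: one defines $\sigma$, and another produces $\LL$.

For $d\geq2$, Coutin and Qian \cite{CQ} proved that $X^n$ converges as a rough path if and only if $H>1/4$. In that range $x^n$ converges almost surely when $M$ is compact. For $H\leq1/4$ there are still rough paths above $X$ \cite{LV,NT}, but they are not limits of $X^n$. Unterberger \cite{Un} proved that the diverging L\'evy area of a smooth approximation, once rescaled, converges to a Brownian motion. The closest earlier result is due to Hairer \cite{Ha}. He showed that if a mollified fBm is multiplied by a suitable vanishing constant, then the solutions of a differential equation driven by it converge to a diffusion driven by the brackets $[V_i,V_j]$. By scaling, this regime corresponds to times of order $\theta_n$. In (\ref{dev}) the brackets are vertical, so on that scale the point does not move at all. To our knowledge, nothing was known about $x^n$ on longer scales.

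The power $1-2H$ of a fast generator first appeared in work of Hairer and Li \cite{HL}. They treat $H>1/3$ and a given fast Markov process that is independent of the fBm. Brownian limits of geodesic flows with an imposed fast rotation were obtained in \cite{Li,ABT}. In Theorem \ref{main} no fast process is put into the equation.

\medskip
We give three applications. The first answers the Wong--Zakai question for (\ref{dev}), with no rescaling.

\begin{theorem}\label{fixed}
Let $H\leq1/4$, and let $M$ be compact and connected with $M_+=M$. For $0<t_1<\dots<t_k$,
\[
(X,x^n_{t_1},\dots,x^n_{t_k})\overset{\rm Law}{\longrightarrow}(X,U_1,\dots,U_k),
\]
where $U_1,\dots,U_k$ are uniformly distributed on $M$, and $X,U_1,\dots,U_k$ are independent.
\end{theorem}

The second shows that on a surface the zeros of the curvature act as barriers.

\begin{prop}\label{surf}
If $M$ is any compact surface with Gauss curvature $K$, then Theorem \ref{main} applies whenever $K(x_0)\neq0$. The generator is a constant multiple of $\dv(|K|^{2-4H}\nabla)$, and the limit process never reaches $\{K=0\}$.
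\end{prop}

Our main estimate, Proposition \ref{key}, is stated for general vector fields. We illustrate this with a linear equation. Take $d=2$ and regard $X$ as complex valued. The approximations of $dz=z\,dX$ converge to $z_0e^X$ for every $H$. A complex conjugation changes the behavior completely.

\begin{prop}\label{lin}
Let $H\leq1/4$, and let $dz^n_t=\overline{z^n_t}\,dX^n_t$ with $z^n_0=1$. For every $t>0$,
\[
\theta_n^{1-2H}\log|z^n_t|\overset{L^2}{\longrightarrow}\Gamma(2H+1)\,(8\sigma^2)^{1-2H}\,t .
\]
\end{prop}

The dyadic mesh is only a convention. The proofs are unchanged if $2^n$ is replaced everywhere by any sequence tending to infinity. When $\xi$ has a finite lifetime, the proof describes $x^n$ until it leaves a compact subset of $M_+$, and we do not treat what happens afterwards.

Section 2 contains the tools and the estimates on the signature. Theorem \ref{main} is proved in Section 3, and the applications in Section 4.

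\section{Elements of Gaussian analysis and rough paths}

We first change scale. Set
\[
\e=\theta_n^H,\qquad h=2^{-n}/\theta_n,\qquad B_s=\e^{-1}X_{\theta_ns}.
\]
Then $B$ is a fBm and $X^n_{\theta_ns}=\e B^h_s$, where $B^h$ is the linear interpolation of $B$ with mesh $h$. The time $\theta_n^{1-2H}t$ becomes $s=t/\e^2$. We have $\e=h^{1/4-H}$ if $H<1/4$, and $\log(1/h)=\e^{-4}+\log\e^4$ if $H=1/4$. Put
\[
\omega_k(\tau)=\tau^{k/4-1/2+H}.
\]
For large $n$, $h\leq\tau\leq1$ and $k\geq3$,
\begin{equation}\label{scales}
\e\tau^H\leq\tau^{1/4},\qquad(\e\tau^H)^k\leq\e^{2+H}\omega_k(\tau),\qquad h^{k/4}\leq\e^{2+H}\omega_k(h).
\end{equation}
The second inequality follows by applying the first to the factor $(\e\tau^H)^{k-2-H}$.

Let $\T=\{2^jh:j\geq0\}$. A \emph{block} is an interval $[t,t+\tau]$ with $\tau\in\T$ and $t\in\tau\N$. We write $Y=O(a)$ if $\|Y\|_p\leq C_pa$ for all $p<\infty$, with $C_p$ independent of $n$ and of the block or time considered. For Gaussian polynomials of bounded degree it suffices to check $p=2$, by hypercontractivity.

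\medskip
Let $\W$ be an $\R^d$-valued white noise on the set of intervals $(a,b)\subset\R$, with control measure $H(1-2H)(b-a)^{2H-2}da\,db$. The set of intervals containing exactly one of $s$ and $t$ has measure $|t-s|^{2H}$. Following \cite{Ta}, we may therefore take
\[
B_t=\int\big({\bf1}_{(a,b)}(t)-{\bf1}_{(a,b)}(0)\big)\,\W(da\,db).
\]
We use three kinds of $\sigma$-fields, each generated by a restriction of $\W$:
\begin{itemize}
\item $\mathcal E_I$, from the intervals with an endpoint in $I$;
\item $\G_\tau$, from the intervals that meet $\tau\Z$;
\item $\F^\tau_t$, for $t\in\tau\N$, from the intervals that meet $\tau\Z$ or lie in $(-\infty,t)$.
\end{itemize}
The last two decrease as $\tau\in\T$ increases. The increments of $B$ in $I$ are $\mathcal E_I$-measurable, and conditioning on $\G_\tau$ preserves $\mathcal E_I$-measurability. Write
\[
B^h=\beta^\tau+\gamma^\tau,\qquad\beta^\tau=E[B^h\,|\,\G_\tau].
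\]
On a block $I=[t,t+\tau]$ this decomposition has two properties.

{\bf(P1)} The path $\gamma^\tau$ vanishes at both ends of $I$ and involves only intervals contained in $I$. Hence its restriction to $I$ is independent of $\F^\tau_t$.

{\bf(P2)} The increments of $\beta^\tau$ over the subblocks of length $h$ are independent, and for each component their variances add up to $\tau^{2H}$. Indeed, such an increment involves only intervals with one endpoint in the subblock and the other outside $I$.

\medskip
For an interval $I$, let $S_I=(S_I^{(k)})_{k\geq0}$ be the signature of $\e B^h$ on $I$. It is an element of the tensor algebra over $\R^d$, with entries
\[
S_I^{i_1\dots i_k}=\e^k\int_{s_1<\dots<s_k,\ s_j\in I}dB^{h,i_1}_{s_1}\cdots dB^{h,i_k}_{s_k}.
\]
We use the shuffle identities and Chen's identity $S_I=S_{I'}\otimes S_{I''}$, where $I',I''$ always denote the two halves of $I$ (see \cite{FV}). The quantity $\|S_I\|_*=\max_{1\leq k\leq4}(k!|S_I^{(k)}|)^{1/k}$ is subadditive under concatenation. Let $\nu_I$ be the associated $9/2$-variation norm on $I$.

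In the rest of this section $V_1,\dots,V_d$ are arbitrary smooth vector fields, bounded with all their derivatives, on a compact manifold or a Euclidean space. Let $u_s$ solve $du=\e\sum_iV_i(u)\,dB^{h,i}$ from a fixed point, and let $\Phi_I$ be the flow of this equation over $I$. To a tensor $Z$ of order $k$ we associate the operator $Z(V)=\sum Z^{i_1\dots i_k}V_{i_1}\cdots V_{i_k}$. Let $[F]_q$ be the sum of the uniform norms of the derivatives of $F$ of orders $1,\dots,q$. The Euler estimate of Davie and Friz--Victoir \cite[Corollary 10.15]{FV} gives, for every $m\geq4$,
\begin{equation}\label{euler}
\sup_u\Big|F(\Phi_Iu)-\sum_{k=0}^mS_I^{(k)}(V)F(u)\Big|\leq C_m[F]_{m+1}\,\nu_I^{m+1}.
\end{equation}
To obtain this form, embed the state space in a Euclidean space and add $F(u)/[F]_{m+1}$ as a coordinate.

Finally, define
\[
\Sigma^{ijkl}=\frac{\sigma^2}2(\delta_{ik}\delta_{jl}-\delta_{il}\delta_{jk}),\qquad\A=\Sigma(V)=\frac{\sigma^2}2\sum_{i<j}[V_i,V_j]^2,
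\]
and let $P_s=e^{s\A}$ be the corresponding Markov semigroup. It satisfies $[P_sF]_q\leq C_q[F]_q$ for $s\leq1$.

\subsection{Preliminary results}

The first lemma plays the role of stochastic sewing \cite{Le}. Its proof is a case of the variance drop inequality (see \cite{MB}).

\begin{lemma}\label{sum}
Let $I$ be a block of length $\tau$. For every block $J\subset I$ let $\Xi_J$ be $\mathcal E_J$-measurable, with $\|\Xi_J\|_2\leq A|J|^a$. If $a>1/2$, then $\|\sum_J(\Xi_J-E\Xi_J)\|_2\leq C_aA\tau^a$. If $a>1$, then $\|\sum_J\Xi_J\|_2\leq C_aA\tau^a$.
\end{lemma}

\pf
Consider the blocks $J$ of a given length $r$. A chaos kernel of $\Xi_J$ of positive order vanishes unless its first argument is an interval with an endpoint in $J$. At almost every point, at most two of these kernels are therefore nonzero. Hence ${\rm Var}\sum_{|J|=r}\Xi_J\leq2(\tau/r)A^2r^{2a}$. Summing the square roots over $r\in\T$, $r\leq\tau$, proves the first claim. The second follows from the triangle inequality.
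\qed

For a block $I$ of length $\tau$, set $\bar S_I=E[S_I\,|\,\G_\tau]$.

\begin{lemma}\label{low}
Let $I$ be a block of length $\tau\leq1$. Then $\bar S^{(k)}_I=O((\e\tau^H)^k)$ for $k\leq3$, and
\[
|ES_I^{(4)}|\leq C\tau,\qquad|ES_I^{(4)}-\tau\Sigma|\leq C\e^{2+H}\omega_4(\tau).
\]
\end{lemma}

\pf
We may take $I=[0,\tau]$, and we drop the indices $I$ and $\tau$. The $k$th level of the signature of $\beta$ on $[0,jh]\subset I$ is $O(\tau^{kH})$, by induction on $k$. Indeed, a new step $\Delta$ adds to it the terms (level $k-i$)$\,\otimes\Delta^{\otimes i}/i!$, $i\geq1$. By (P2), the terms with $i=1$ are martingale differences. For $i\geq2$ we use $\sum\|\Delta\|_2^i\leq C\tau^{iH}$.

Now expand the signature of $\beta+\gamma$ and integrate out $\gamma$. Terms of odd degree in $\gamma$ disappear. Let $v(s)={\rm Var}\,\gamma^1_s\leq\tau^{2H}$. Since $\gamma_0=\gamma_\tau=0$, the second level of $\gamma$ has mean $0$ on $I$, and mean $\frac12v(s)\,{\rm Id}$ on both $[0,s]$ and $[s,\tau]$. Also $E[\gamma_s\otimes(\gamma_\tau-\gamma_s)]=-v(s)\,{\rm Id}$. So $\gamma$ adds nothing at levels one and two. At level three it adds linear combinations of the integrals $\int_Iv\,d\beta^i$, which are $O(\tau^{3H})$ by (P2). This proves the first claim.

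By Wick's formula, $ES^{ijkl}=a_1\delta_{ij}\delta_{kl}+a_2\delta_{ik}\delta_{jl}+a_3\delta_{il}\delta_{jk}$. The shuffle identities give
\begin{align*}
&E[(S^1)^4]=24(a_1+a_2+a_3),\qquad E[S^1S^{122}]=2a_1+a_2+a_3,\\
&E[S^{12}S^{21}]=2a_2+4a_3.
\end{align*}
Since $S^1$ is $\G_\tau$-measurable, the first claim shows that the first two quantities are $O((\e\tau^H)^4)$. Hence so are $a_1$ and $a_2+a_3$.

The variables $S^{12}$ and $S^{21}$ are symmetric Riemann sums. For integers $i,j\geq0$,
\[
E\big[\tfrac12(B^1_i+B^1_{i+1})(B^1_{j+1}-B^1_j)\big]=c_j+\varrho(i-j),
\]
where $c_j=\frac12((j+1)^{2H}-j^{2H})$ and $\varrho(k)=\frac14(|k+1|^{2H}-|k-1|^{2H})$. Let $N=\tau/h$. Both $\sum_{j<N}c_j$ and $\sum_{|k|<N}|\varrho(k)|$ are $O(N^{2H})$. By scaling,
\begin{align*}
E[S^{12}S^{21}]&=(\e h^H)^4\sum_{0\leq i,j<N}\big(c_j+\varrho(i-j)\big)\big(c_i-\varrho(i-j)\big)\\
&=-(\e h^H)^4\sum_{|k|<N}(N-|k|)\varrho(k)^2+O((\e\tau^H)^4).
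\end{align*}
If $H<1/4$, the last sum is $\sigma^2N+O(N^{4H})$, and $(\e h^H)^4N=\tau$. If $H=1/4$, it is $\sigma^2N\log N+O(N)$, and
\[
(\e h^H)^4N\log N=\tau+\e^4\tau\log(\e^4\tau).
\]
This number lies in $[0,\tau]$ and equals $\tau+O(\e^3\tau^{3/4})$. In both cases we conclude by (\ref{scales}).
\qed

\begin{lemma}\label{size}
Let $I$ be a block of length $\tau\leq1$. Then $S_I^{(k)}=O(\tau^{k/4})$ for every $k$, and $\nu_I=O(\tau^{1/4})$.
\end{lemma}

\pf
For $k=1$ use (\ref{scales}). For $k=2$, note that $E|S_I^{(2)}|^2$ is a linear combination of entries of $ES_I^{(4)}$. For $k\geq3$, Chen's identity gives $S_I^{(k)}=\sum_{J\subset I}\Xi_J$. Here $\Xi_J=S_J^{(k)}$ if $|J|=h$, and $\Xi_J=\sum_{0<i<k}S^{(i)}_{J'}\otimes S^{(k-i)}_{J''}$ otherwise. By induction $\Xi_J=O(|J|^{k/4})$, and Lemma \ref{sum} applies. For $k=3$ the mean vanishes by symmetry, and for $k=4$ it is bounded by Lemma \ref{low}.

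The same bounds hold on dyadic subintervals shorter than $h$, where the path is linear. Let $m_j$ be the maximum of $\|S_J\|_*$ over the dyadic subintervals of $I$ of length $2^{-j}\tau$. Then $\|m_j\|_p\leq C_p2^{j/p}(2^{-j}\tau)^{1/4}$. Dyadic chaining gives $\|S_J\|_*\leq2(|J|/\tau)^{2/9}\sum_j2^{2j/9}m_j$ for every interval $J\subset I$. Thus $\nu_I\leq2\sum_j2^{2j/9}m_j$, and we take $p>36$.
\qed

The next lemma says that, to first order in $\e$, the conditional signature is that of the path $\e\beta^\tau_s+s\Sigma$. For a block $I=[t,t+\tau]$ define
\[
L_I=\e\int_0^\tau e^{s\Sigma}\otimes d\beta^\tau_{t+s}\otimes e^{(\tau-s)\Sigma},\qquad Z_I=e^{\tau\Sigma}+L_I,\qquad D_I=\bar S_I-Z_I.
\]
Only the levels $4j+1$ of $L_I$ are nonzero, and $Z_I^{(2)}=0$, $Z_I^{(3)}=0$. Also $D_I^{(0)}=0$ and $D_I^{(1)}=0$.

\begin{lemma}\label{cond}
Let $I$ be a block of length $\tau\leq1$. Then $D_I^{(k)}=O(\e^2\omega_k(\tau))$ for all $k\geq2$, and $D_I^{(k)}=O(\e^{2+H}\omega_k(\tau))$ for $k=3,4,5$.
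\end{lemma}

\pf
The cases $k=2,3$ follow from Lemma \ref{low} and (\ref{scales}). By (P2), we have $L_I^{(k)}=O(\e\tau^{H+(k-1)/4})$. Hence $Z_I^{(k)}$, like $\bar S_I^{(k)}$, is $O(\tau^{k/4})$. By the last inequality in (\ref{scales}), this settles the case $\tau=h$.

Let $\tau>h$. By (P1), $S_{I'}$ and $S_{I''}$ are independent given $\G_{\tau/2}$. Moreover $E[\beta^{\tau/2}\,|\,\G_\tau]=\beta^\tau$. Therefore
\[
\bar S_I=E[\bar S_{I'}\otimes\bar S_{I''}\,|\,\G_\tau],\qquad Z_I=E[Z_{I'}\otimes Z_{I''}-L_{I'}\otimes L_{I''}\,|\,\G_\tau].
\]
Subtracting and iterating, we get $D_I=E[\sum_{J\subset I}\Xi_J\,|\,\G_\tau]$. Here $\Xi_J=D_J$ if $|J|=h$, and otherwise
\[
\Xi_J=D_{J'}\otimes(\bar S_{J''}-1)+(Z_{J'}-1)\otimes D_{J''}+L_{J'}\otimes L_{J''}.
\]
Each $\Xi_J$ is $\mathcal E_J$-measurable. If $|J|>h$, its $k$th level involves only lower levels of $D$, and the last term contributes only to the levels $4j+2$. We estimate these blocks level by level.

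\smallskip\noindent
{\it Case $k=4$.} By Lemma \ref{low}, $\Xi_J^{(4)}=O((\e|J|^H)^4)=O(\e^{2+H}\omega_4(|J|))$. Lemma \ref{sum}, with $a=1/2+H$, bounds $D_I^{(4)}-ED_I^{(4)}$. The mean is $ES_I^{(4)}-\tau\Sigma$, which was estimated in Lemma \ref{low}.

\smallskip\noindent
{\it Case $k=5$.} Since $\bar S^{(3)}=D^{(3)}$, each term of $\Xi_J^{(5)}$ contains a factor $D^{(3)}$ or $D^{(4)}$. Thus $\Xi_J^{(5)}=O(\e^{2+H}\omega_5(|J|))$. For every $J$ this variable is odd in $\W$, hence centered. Lemma \ref{sum} applies with $a=3/4+H$.

\smallskip\noindent
{\it Case $k\geq6$.} By induction and the bound on $L$, we have $\Xi_J^{(k)}=O(\e^2\omega_k(|J|))$. The second part of Lemma \ref{sum} applies, because $a=k/4-1/2+H>1$.
\qed

Define $\Pi_IF(u)=E[F(\Phi_Iu)\,|\,\G_\tau]$ by integrating out $\gamma^\tau$. If $I=[t,t+\tau]$ and $F$ is an $\F^\tau_t$-measurable random function, then $E[F(u_{t+\tau})\,|\,\F^\tau_t]=\Pi_IF(u_t)$ by (P1). Let $\tau(\kappa)$ be the largest element of $\T$ not exceeding $\e^\kappa$.

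\begin{lemma}\label{exp}
Fix $0<\kappa\leq H/2$ and let $\tau=\tau(\kappa)$. There are an integer $q=q(\kappa)$ and, for each block $I=[t,t+\tau]$, a random variable $Y_I=O(\tau^{1+H})$ with the following property. For all smooth $F$, uniformly in $u$, and with $b_t=B_{t+\tau}-B_t$,
\begin{align}
&\Big|\Pi_IF-P_\tau F-\e\sum_i\int_0^\tau P_sV_iP_{\tau-s}F\,d\beta^{\tau,i}_{t+s}-\bar S_I^{(2)}(V)F\Big|\leq\e^2Y_I[F]_q,\label{fine}\\
&\Big|\Pi_IF-P_\tau F-\e\sum_ib_t^iV_iF\Big|\leq\e Y_I[F]_q.\label{crude}
\end{align}
\end{lemma}

\pf
Take an integer $\ell\geq3/\kappa$, and condition (\ref{euler}) with $m=4\ell+1$. By Lemma \ref{size} the error is $[F]_{m+1}O(\e^3)$. Now write $\bar S_I=Z_I+D_I$. We have $D_I^{(2)}=\bar S_I^{(2)}$. Since $\e^H\leq4\tau^2$, Lemma \ref{cond} gives $D_I^{(k)}=O(\e^2\tau^{1+H})$ for every $k\geq3$.

The sum $\sum_{k\leq m}Z_I^{(k)}(V)F$ is obtained from the two semigroup terms in (\ref{fine}) by replacing $P_\tau F$ and $P_sV_iP_{\tau-s}F$ by their Taylor polynomials of degree $\ell$, in $\tau$ and in $(s,\tau-s)$ respectively. Integration by parts gives, for any $C^1$ function $g$,
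\begin{equation}\label{ibp}
\Big|\int_0^\tau g(s)\,d\beta^\tau_{t+s}\Big|\leq\big(\sup|g|+\tau\sup|g'|\big)\sup_{0\leq s\leq\tau}|\beta^\tau_{t+s}-\beta^\tau_t|.
\end{equation}
The last supremum is $O(\tau^H)$ by (P2) and Doob's inequality. For $q$ large, the Taylor remainders therefore contribute $[F]_qO(\tau^{\ell+1})$. This proves (\ref{fine}). To deduce (\ref{crude}), apply (\ref{ibp}) to $g(s)=P_sV_iP_{\tau-s}F-V_iF$ and use $\bar S_I^{(2)}=O(\e^2)$.
\qed

\section{Proof of Theorem \ref{main}}

We use three block lengths $\tau_0\leq\tau\leq T$. Let $\tau_0=\tau(H/2)$ and $q_0=q(H/2)$. Fix $\kappa\in(0,H/2]$ with $\kappa(4q_0+5)<1/2$, and let $\tau=\tau(\kappa)$. Let $T$ be the largest element of $\T$ not exceeding $\tau^{-4}$. Then
\begin{equation}\label{T}
\tau\to0,\qquad T\to\infty,\qquad\e^{1/2}T^{q_0+1}/\tau\to0 .
\end{equation}

Until the last step we assume that $M$ is compact. Let $\widehat M$ be the compact space obtained from $M$ by collapsing $M\setminus M_+$, if it is nonempty, to a point. For arbitrary times $r_n\in T\N$, set $y^n_t=\pi(u_{r_n+t/\e^2})$. We will establish two statements.

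\medskip\noindent
{\bf(A)} {\it Identification of the limit.} Let $\eta_n$ be uniformly bounded $\F^T_{r_n}$-measurable probability densities. Every limit point of the laws of $y^n$ under $\eta_nP$ solves the martingale problem for $\LL$ with test functions in $C_c^\infty(M_+)$.

\medskip\noindent
{\bf(B)} {\it Tightness.} The sequence $y^n$ is tight in $C([0,\infty),\widehat M)$.

\medskip
Both rest on the next proposition, in which the vector fields are arbitrary, as in Section 2. For a function $f$, put
\[
Q_s^{ij}=-V_i\A P_sV_jf,\qquad\mathcal Kf=H\sum_i\int_0^\infty s^{2H-1}Q_s^{ii}\,ds .
\]

\begin{prop}\label{key}
Let $f$ be smooth with bounded derivatives. Assume that:
\begin{itemize}
\item[(i)] $[V_i,V_j]f=0$ for all $i,j$;
\item[(ii)] there is $c>0$ such that, for all $q,i,j$ and all $r,s\geq0$,
\[
|P_sV_jf|_{C^q}\leq C_qe^{-cs},\qquad|P_rQ_s^{ij}|_{C^q}\leq C_q(1+r)^qe^{-cs};
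\]
\item[(iii)] $P_r\mathcal Kf$ converges uniformly as $r\to\infty$ to a function, denoted by $\LL f$.
\end{itemize}
Then there are $\F^T_t$-measurable variables $G_t=f(u_t)+O(\e)$, $t\in T\N$, such that
\[
\lim_{n\to\infty}\ \sup_{t\in T\N}\Big\|\frac1{\e^2T}E[G_{t+T}-G_t\,|\,\F^T_t]-\LL f(u_t)\Big\|_2=0 .
\]
\end{prop}

The proposition is proved in Steps 1 and 2.

\subsubsection*{Step 1: The corrector}

Write $\beta=\beta^\tau$. For $t\in\tau\N$ define the $\G_\tau$-measurable function
\[
\chi_t=\sum_j\int_0^\infty P_sV_jf\,d\beta^j_{t+s}=-\sum_j\int_0^\infty(\beta^j_{t+s}-\beta^j_t)\,\A P_sV_jf\,ds .
\]
By (ii), $|\chi_t|_{C^q}=O(1)$ for every $q$. The semigroup property gives
\begin{equation}\label{cell}
\chi_t=\sum_j\int_0^\tau P_sV_jf\,d\beta^j_{t+s}+P_\tau\chi_{t+\tau}.
\end{equation}
Let $I=[t,t+\tau]$. By (i), $P_sf=f$ and $V_iV_jf$ is symmetric in $i,j$. The latter implies $\bar S_I^{(2)}(V)f=\frac12\e^2\sum_{i,j}b_t^ib_t^jV_iV_jf$. Also $\int_0^\infty Q_s^{ij}ds=V_iV_jf$.

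Set $\widetilde G_t=f(u_t)+\e\chi_t(u_t)$. Apply (\ref{fine}) to $f$ and (\ref{crude}) to $\chi_{t+\tau}$. The terms of order $\e$ cancel by (\ref{cell}), and we obtain
\begin{equation}\label{drift}
E[\widetilde G_{t+\tau}-\widetilde G_t\,|\,\F^\tau_t]=\e^2\sum_{i,j}\int_0^\infty Q_s^{ij}(u_t)\,\zeta_t^{ij}(s)\,ds+O(\e^2\tau^{1+H}),
\end{equation}
where
\[
\zeta_t^{ij}(s)=b_t^i\Big(\beta^j_{t+\tau+s}-\tfrac12\big(B^j_t+B^j_{t+\tau}\big)\Big).
\]
The factor in parentheses is $O(1+s)$.

Since $b_t$ is $\G_\tau$-measurable, we may replace $\beta$ by $B^h$ when computing the mean. We find $E\zeta_t^{ij}(s)=\delta_{ij}\phi(s)$, where $\phi$ is the linear interpolation with mesh $h$ of $\frac12((s+\tau)^{2H}-s^{2H})$. The midpoint has canceled a term of order $\tau^{2H}$, as it does in the symmetric variations of \cite{NZ}. Now $\phi(s)/\tau\to Hs^{2H-1}$ for $s>0$. Moreover $\phi(s)/\tau\leq H(s/2)^{2H-1}$ for $s\geq h$, and $\int_0^h\phi/\tau\leq\tau^{2H}$. By dominated convergence,
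\begin{equation}\label{mean}
\frac1\tau\sum_i\int_0^\infty Q_s^{ii}\phi(s)\,ds\longrightarrow\mathcal Kf\quad\text{uniformly}.
\end{equation}

\subsubsection*{Step 2: Averaging over a big block}

Fix $t_0\in T\N$, and let $t$ run over $\tau\N\cap[t_0,t_0+T)$. Write $Q_s^{ij}(u_t)-P_{t-t_0}Q_s^{ij}(u_{t_0})$ as the sum of the increments of $r\mapsto P_{t-r}Q_s^{ij}(u_r)$ along $\tau_0\N$. By (ii) and by (\ref{crude}) at mesh $\tau_0$, each increment has conditional mean $O(\e T^{q_0}e^{-cs})$. There are at most $T/\tau_0$ increments, so
\begin{equation}\label{freeze}
E[Q_s^{ij}(u_t)\,|\,\F^{\tau_0}_{t_0}]=P_{t-t_0}Q_s^{ij}(u_{t_0})+O(\e^{1/2}T^{q_0+1}e^{-cs}).
\end{equation}
The variables $\zeta_t^{ij}(s)$ are $\F^{\tau_0}_{t_0}$-measurable, and $u_{t_0}$ is $\F^T_{t_0}$-measurable. Sum (\ref{drift}) over $t$ and use (\ref{freeze}) and (\ref{T}). This gives, in $L^2$,
\begin{equation}\label{big}
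\frac1{\e^2}E[\widetilde G_{t_0+T}-\widetilde G_{t_0}\,|\,\F^T_{t_0}]=\sum_{t,i,j}\int_0^\infty P_{t-t_0}Q_s^{ij}(u_{t_0})\,E[\zeta_t^{ij}(s)\,|\,\F^T_{t_0}]\,ds+o(T).
\end{equation}

Let a hat denote conditional expectation given $\F^T_{t_0}$. For $Y,Y'$ in the first chaos,
\[
\widehat{YY'}-E[YY']=\widehat Y\widehat{Y'}-E[\widehat Y\widehat{Y'}].
\]
Hence $\|\widehat\zeta_t^{ij}(s)-\delta_{ij}\phi(s)\|_2\leq C(1+s)\|\widehat b^i_t\|_2$. By (P1), $\widehat b_t=\beta^T_{t+\tau}-\beta^T_t$. By (P2) and the Cauchy--Schwarz inequality,
\[
\sum_t\|\widehat b_t^i\|_2\leq(T/\tau)^{1/2}T^H\leq C\tau^{1/2}T .
\]
We may therefore replace the conditional expectations on the right of (\ref{big}) by $\delta_{ij}\phi(s)$. By (\ref{mean}) and (iii), the right-hand side becomes
\[
\tau\sum_tP_{t-t_0}\mathcal Kf(u_{t_0})+o(T)=T\LL f(u_{t_0})+o(T).
\]
All the estimates are uniform in $t_0$. Proposition \ref{key} follows, with $G_t=E[\widetilde G_t\,|\,\F^T_t]$.
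\qed

\subsubsection*{Step 3: The frame bundle}

We return to the horizontal vector fields and check (i)--(iii) for $f\in C_c^\infty(M_+)$, viewed as a function on $O(M)$. Identify a tensor field with the function on $O(M)$ giving its components in the frame $u$. Then $V_i$ acts as $\nabla_{ue_i}$, where $(e_i)$ is now the canonical basis of $\R^d$. The bracket $[V_i,V_j]$ is the vertical field $u\mapsto-R(ue_i,ue_j)u$. This gives (i).

Fix $x$, and identify bivectors at $x$ with skew-symmetric endomorphisms. Let $(E_a)$ be an orthonormal basis of eigenvectors of the symmetric operator $E\mapsto R(E)$. On the fiber above $x$ set
\[
Y_a(u)=R(E_a)u,\qquad o_a^{ij}(u)=\langle E_a,ue_i\wedge ue_j\rangle .
\]
Then $[V_i,V_j]=-\sum_ao_a^{ij}Y_a$ and $\sum_{i<j}o_a^{ij}o_b^{ij}=\delta_{ab}$. The rotations $e^{tR(E_a)}$ fix $E_a$, so $Y_ao_a^{ij}=0$. Consequently
\[
\sum_{i<j}[V_i,V_j]^2F=\sum_{a,b}\sum_{i<j}Y_a\big(o_a^{ij}o_b^{ij}Y_bF\big)=\sum_aY_a^2F .
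\]
Thus $\A$ acts on tensor fields of order $k$ as $-\Lambda_k$, where $\Lambda_k=-\frac12\sigma^2\sum_aR(E_a)^2$ and $R(E_a)$ is extended to tensors as a derivation. This expression does not depend on the orthonormal basis $(E_a)$. So $\Lambda_k$ is a smooth field of nonnegative symmetric endomorphisms, and $\Lambda_1=\Lambda$.

It follows that the functions $P_sV_jf$ are the components of $e^{-s\Lambda}\nabla f$. Likewise, the $P_rQ_s^{ij}$ are the components of $e^{-r\Lambda_2}\nabla(\Lambda e^{-s\Lambda}\nabla f)$. Choose $c>0$ such that $\Lambda\geq2c$ on the support of $f$. By Duhamel's formula, the derivatives of order $q$ of $e^{-r\Lambda_2}$ are bounded by $C_q(1+r)^q$. On the support of $f$, those of $e^{-s\Lambda}$ are bounded by $C_q(1+s)^qe^{-2cs}$. This proves (ii). Finally,
\[
\mathcal Kf=H\dv\Big(\int_0^\infty s^{2H-1}\Lambda e^{-s\Lambda}\nabla f\,ds\Big)=H\Gamma(2H)\dv\big(\Lambda^{1-2H}\nabla f\big).
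\]
This function is constant on the fibers, so it is fixed by $P_r$. Hence (iii) holds with the operator $\LL$ of (\ref{gen}).

\subsubsection*{Step 4: Proof of (A) and (B)}

We work on a fixed interval $0\leq t\leq t_1$. We will use repeatedly that the maximum of at most $\e^{-3}$ variables of order $O(\e^a)$, $a>0$, tends to zero in every $L^p$.

Let $\bar y^n$ be the step process obtained by sampling $y^n$ at the multiples of $\e^2T$, and let $f\in C_c^\infty(M_+)$. By Proposition \ref{key} and Doob's decomposition of $G$, the process
\[
f(\bar y^n_t)-\int_0^t\LL f(\bar y^n_s)\,ds
\]
differs from a martingale by a process whose supremum tends to zero in $L^2$. This remains true under $\eta_nP$. Together with the constants, the functions $f$ span a dense subalgebra of $C(\widehat M)$. By the tightness criterion for approximate martingale problems \cite[Chapter 3, Theorems 9.1 and 9.4]{EK}, the sequence $\bar y^n$ is tight in $D([0,\infty),\widehat M)$. Each limit point $y$, under $P$ or under $\eta_nP$, solves the martingale problem.

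For $|a|\leq\sup|f|$ we have $|\LL(f-a)^2|\leq C$ and $|\LL(f-a)^4|\leq C(f-a)^2$. Taking $a=f(y_s)$ gives $E|f(y_t)-f(y_s)|^4\leq C|t-s|^2$, so $y$ is continuous. In particular, the largest jump $J_n$ of $f(\bar y^n)$ on $[0,t_1+1]$ tends to zero in $L^2$.

It remains to show that $f(y^n)-f(\bar y^n)\to0$ uniformly in probability. Let $[t_0,t_0+T]$ be one of the big blocks involved, and let $r\in\tau\N$ belong to it. By (\ref{drift}) and (\ref{T}),
\[
f(u_r)-f(u_{t_0})=E[f(u_{t_0+T})-f(u_{t_0})\,|\,\F^\tau_r]+O(\e).
\]
The conditional expectation is bounded in absolute value by $E[J_n\,|\,\F_r^\tau]$. By Doob's inequality, its maximum over $r$ tends to zero in $L^2$. Finally, the oscillation of $f(u)$ on a block $I$ of length $\tau$ is at most $C(\nu_I+\nu_I^5)=O(\tau^{1/4})$, by (\ref{euler}) with $m=4$ and Lemma \ref{size}. This proves (A) and (B).

\subsubsection*{Step 5: Localization}

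Let now $M$ be complete, and take $r_n=0$ and $\eta_n=1$. Given $t_1,\delta>0$, choose an open set $O$ with compact closure in $M_+$, such that $\xi$ stays in $O$ during $[0,t_1]$ with probability at least $1-\delta$. A neighborhood of $\overline O$ is isometric to an open subset of a compact manifold $M'$: double a smooth compact domain containing it and extend the metric. The developments on $M$ and on $M'$ agree until they leave $O$.

The martingale problem for a smooth elliptic operator, stopped on leaving $O$, has a unique solution. By (A) and (B), every limit point on $M'$ thus has the law of $\xi$ up to that exit time. The paths that stay in $O$ form an open set $\Omega_O\subset C([0,t_1],M)$. Hence, for every open $U\subset C([0,t_1],M)$,
\[
\liminf_{n\to\infty}P(y^n\in U)\geq P(\xi\in U\cap\Omega_O)\geq P(\xi\in U)-\delta .
\]
Letting $\delta\to0$ proves Theorem \ref{main}.
\qed

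\section{Applications}

\subsection{The Wong--Zakai approximations at fixed times}

\noindent{\it Proof of Theorem \ref{fixed}.}
Let $g\in C^\infty(M)$ have mean zero. Let $\eta$ be a fixed Lipschitz function, with values in $[1,2]$, of $X_{s_1},\dots,X_{s_l}$ and $x^n_{t_1},\dots,x^n_{t_{k-1}}$. By induction on $k$, it suffices to prove that $E[\eta\,g(x^n_{t_k})]\to0$.

Since $\theta_nT\to0$, we may move each $s_i$ to the nearest point of $\theta_nT\N$. The variables $X_{s_i}$ are then $\G_T$-measurable. Fix $a>0$, and let $r_n$ be the largest element of $T\N$ below $t_k/\theta_n-a/\e^2$. Then $\theta_nr_n\to t_k$, so $\eta$ is $\F^T_{r_n}$-measurable for large $n$. Moreover $x^n_{t_k}=y^n_{a+o(1)}$. Statements (A) and (B), with $\eta_n=\eta/E\eta$, give
\[
\limsup_{n\to\infty}\big|E[\eta\,g(x^n_{t_k})]\big|\leq2\sup|e^{a\LL}g| .
\]
The operator $\LL$ is elliptic and symmetric on a compact connected manifold. So the right-hand side tends to zero as $a\to\infty$.
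\qed

\subsection{Surfaces}

\noindent{\it Proof of Proposition \ref{surf}.}
Here $\Lambda=\frac12\sigma^2K^2$ and $M_+=\{K\neq0\}$. We only have to show that $\xi$ has infinite lifetime in $M_+$. For $0<\delta<1$, let $g(k)=\int_0^k|r|^{-1}{\bf1}_{\{\delta^2<|r|<\delta\}}dr$ and $\phi_\delta=|g(K)|/\log(1/\delta)$. Then $\phi_\delta$ is Lipschitz with compact support in $M_+$, takes values in $[0,1]$, and tends to $1$ on $M_+$ as $\delta\to0$. Since $2-4H\geq1$,
\[
\int|K|^{2-4H}|\nabla\phi_\delta|^2\leq\frac{\int g'(K)|\nabla K|^2}{\log^2(1/\delta)}=-\frac{\int g(K)\Delta K}{\log^2(1/\delta)}\leq\frac{\int|\Delta K|}{\log(1/\delta)}\longrightarrow0 .
\]
The existence of such functions implies that the Dirichlet form of $\xi$ is recurrent, hence conservative \cite[Section 1.6]{FOT}. So the lifetime is infinite from almost every starting point, and by ellipticity from every starting point.
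\qed

\subsection{A linear equation}

\noindent{\it Proof of Proposition \ref{lin}.}
In the coordinates $z=e^{\rho+i\varphi}$, the vector fields are
\[
V_1=\cos2\varphi\,\partial_\rho-\sin2\varphi\,\partial_\varphi,\qquad V_2=\sin2\varphi\,\partial_\rho+\cos2\varphi\,\partial_\varphi .
\]
Thus $[V_1,V_2]=2\partial_\varphi$ and $\A=2\sigma^2\partial_\varphi^2$. For $f=\rho$ we have $P_sV_jf=e^{-8\sigma^2s}V_jf$ and $(V_1^2+V_2^2)f=2$. Proposition \ref{key} applies, and $\LL f$ is the constant $\lambda=\Gamma(2H+1)(8\sigma^2)^{1-2H}$.

Let $m=\lfloor t/(\theta_nT)\rfloor$. Then, in $L^2$,
\[
G_{mT}-G_0=m\e^2T(\lambda+o(1))+\mathcal M_m,
\]
where $\mathcal M$ is a martingale. Since $\theta_n^{1-2H}m\e^2T\to t$, the first term gives the announced limit.

Let $\Delta$ be the increment of $\rho$ over a block of length $\tau$. Apply (\ref{crude}) to $F=1-\cos(\rho-a)$, with $a$ the value of $\rho$ at the start of the block. As $P_\tau F=F$, we get $E[1-\cos\Delta]\leq C\e$. By (\ref{euler}), the oscillation of $\rho$ on the block is $O(\tau^{1/4})$. The inequality $\Delta^2\leq C(1-\cos\Delta)+|\Delta|^p$, with $p$ large, then gives $E\Delta^2\leq C\e$.

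The increments of $\mathcal M$ therefore have $L^2$ norm at most $C\e^{1/2}T/\tau$, which tends to zero by (\ref{T}). Hence $\theta_n^{2-4H}E\mathcal M_m^2=o(\theta_n^{1-4H})$, which also tends to zero. The same bounds show that $G_0$ and $\log|z^n_t|-G_{mT}$ are bounded in $L^2$, and the proof is complete.
\qed

\end{document}
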